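\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bA}{\mathbf A}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ind}{Ind}
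\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Heegner cycles and Selmer groups over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periods of an elliptic curve $E/\Q$ along the closed geodesics attached to an order in a real quadratic field $K$ define an element $\theta$ of the group ring of the class group of that order. In 1994 Darmon conjectured that $\theta$ lies in a power of the augmentation ideal prescribed by the Mordell--Weil group $E(K)$. We prove the $p$-part of this statement, in every rank, for all primes $p$ outside an explicit finite set. More precisely, we show that $\theta$ is divisible by the Pfaffian of the Selmer complex of $E$ over the ring class field. It follows that $\theta$ annihilates the Selmer group and bounds its size. No ordinarity assumption is made at $p$.
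\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an elliptic curve $E/\Q$ of conductor $N$, with newform $f=\sum a_nq^n$, and a parametrisation $\pi\colon X_0(N)\to E$ of minimal degree. Let $K$ be a quadratic field, with character $\chi_K$, in which every prime dividing $N$ splits. Let $\cO_c\subset K$ be the order of conductor $c$, with $c$ prime to $N$. We write $D$ for its discriminant, $H=H_c$ for its narrow ring class field, and $G=G_c=\Gal(H/K)$ for its narrow class group.

For imaginary $K$, the elements of $G$ index Heegner points on $X_0(N)$. For real $K$, which is the case considered from now on, they index closed geodesics, whose classes $\gamma_\fa\in H_1(X_0(N)(\C),\Z)$ are called \emph{Heegner cycles}. Put
\[
\theta=\sum_{\fa\in G}\pi_*\gamma_\fa\otimes[\fa]\ \in\ H_1(E(\C),\Z)\otimes\Z[G].
\]
By Waldspurger's formula, made explicit in \cite{Po} and \cite{CST}, this element interpolates square roots of central $L$-values. In particular, for a character $\psi$ of conductor exactly $c$,
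\begin{equation}\label{popa}
\theta(\psi)\neq0\quad\Longleftrightarrow\quad L(E/K,\psi,1)\neq0 .
\end{equation}

Let $I$ be the augmentation ideal of $\Z[G]$, and let $r^+$ and $r^-$ be the ranks of the two eigenspaces of $\Gal(K/\Q)$ on $E(K)$. Following Mazur and Tate \cite{MT}, Darmon \cite{Da94} proposed a conjecture of Birch and Swinnerton-Dyer type for $\theta$. We state its order of vanishing part in the sharp form; compare \cite{Da92} and \cite{BD} for imaginary fields.

\medskip\noindent
{\bf Darmon's conjecture.} \emph{The element $\theta$ lies in $H_1(E(\C),\Z)\otimes I^{\max(r^+,r^-)}$.}

\medskip
In particular the square of $\theta$, which plays the role of $L(E/K,s)$, should vanish to order at least the rank of $E(K)$. The difficulty is that Heegner cycles are purely topological objects, with no visible relation to the rational points of $E$.

Let $p$ be a prime, and let $O$ be the ring of integers of a finite extension $L/\Q_p$ containing the values of the characters of $G$. The ring $O[G]$ is a product of local rings, called \emph{blocks}, one for each character $\bar\psi$ of $G$ with values in the residue field $k$ of $O$. The \emph{principal} block is the one with $\bar\psi=1$. We work under the following conditions on $p$ and $\bar\psi$.

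\medskip\noindent
{\bf Hypothesis H.}
\begin{enumerate}
\item $p\nmid 6ND$.
\item The image of $G_\Q$ in $\mathrm{Aut}(E[p])$ contains the normaliser of a Cartan subgroup.
\item $p\nmid\ord_v(j_E)$ for each prime $v$ of multiplicative reduction.
\item If $\ell\mid c$ and $p\mid\ell-\chi_K(\ell)$, then $H^0(K_\lambda,E[p]\otimes\bar\psi)=0$ for all $\lambda\mid\ell$.
\end{enumerate}

\smallskip
These conditions exclude only finitely many $p$, whether or not $E$ has complex multiplication. Conditions (2) and (3) involve only $E$. Condition (4) is empty when $c=1$. For $\bar\psi=1$ it says that $p$ does not divide both $\ell-\chi_K(\ell)$ and $\#E(\cO_K/\lambda)$.

\medskip\noindent
{\bf Theorem A.} \emph{If Hypothesis H holds for $\bar\psi=1$, then
\[
\theta\in H_1(E(\C),\Z_p)\otimes I^{\max(r^+,r^-)} .
\]
Thus Darmon's conjecture is true once the finitely many remaining primes are inverted.}

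\medskip
The component $\theta_R$ of $\theta$ in a block $R$ is an eigenvector for complex conjugation on $E(\C)$. It may therefore be viewed as an element of $R$, well defined up to a unit. Let $\mathcal X_R$ be the Pontryagin dual of the $R$-component of $\Sel_{p^\infty}(E/H)\otimes O$. Theorem A comes from the following statement, which contains the analogue of the ``weak main conjecture'' of \cite{MT}.

\medskip\noindent
{\bf Theorem B.} \emph{Let $R$ be a block satisfying Hypothesis H. Then $\mathcal X_R$ is the cokernel of an alternating matrix over $R$ whose Pfaffian divides $\theta_R$. In particular $\theta_R$ annihilates $\mathcal X_R$, and $\theta_R^2$ lies in its Fitting ideal.}

\medskip
For a character $\psi\colon G\to O^\times$, let $\Sel(E,\psi)$ be the Bloch--Kato Selmer group of $E[p^\infty]\otimes\psi$ over $K$, and let $\ord$ be the normalised valuation of $O$.

\medskip\noindent
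{\bf Theorem C.} \emph{If the reduction of $\psi$ satisfies Hypothesis H, then
\begin{equation}\label{bound}
\mathrm{length}_O\Sel(E,\psi)\le2\ord\theta(\psi).
\end{equation}
If both sides are finite and equal for one character of a block $R$, then they are equal for all its characters, and $\theta_R^2$ generates the Fitting ideal of $\mathcal X_R$.}

\emph{Moreover, if $K\subset K'\subset H$ and $L(E/K',1)\ne0$, then $\Sel_{p^\infty}(E/K')=0$ for all but finitely many $p$.}

\medskip\noindent
{\bf Remark 1.} We prove nothing at the primes excluded by Hypothesis H. Nor do we prove the formula for the leading coefficient which is also proposed in \cite{Da94}. That formula would require the divisibility opposite to the one in Theorem B.

\medskip\noindent
{\bf Remark 2.} The proof has two halves. In \S\S\ref{s:cycles}--\ref{s:rec} we multiply $\theta$ by the non-zero period of an auxiliary character of the opposite sign. We express the product through theta series of weight one, and realise it as the singular part at $p$ of a global cohomology class. This introduces an unknown constant and controls only the localisation of the Selmer group at $p$. However, the constant does not change when $\psi$ is twisted by suitable tamely ramified characters. In \S\S\ref{s:selmer}--\ref{s:main} these twists are assembled into a family over a power series ring. We show that $\theta$ vanishes wherever the Pfaffian does, that the Pfaffian can be made reduced, and that it is non-zero modulo $p$. The last property removes the constant.

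\medskip\noindent
{\bf History and related work.} For imaginary $K$ the order of vanishing was established, after inverting finitely many primes, by Darmon \cite{Da92}; see \cite{CS} for recent progress. For the original conjectures of Mazur and Tate, see Ota \cite{Ot} and Bullach--Honnor \cite{BH}. These works rely on the Euler systems of Heegner points and of Kato.

Much less was known for real $K$. Bergunde and Gehrmann \cite{BG} bound the order of vanishing from below by local terms, which do not involve the rank. Darmon and Rotger \cite{DR17} prove that the $\psi$-part of $E(H)$ is finite when $L(E/K,\psi,1)\neq0$, under a non-vanishing hypothesis. The last assertion of Theorem C was obtained by Longo, Rotger and Vigni \cite{LRV}, building on \cite{BDD}, under the conjecture that Stark--Heegner points are global. I know of no earlier bound for the order of vanishing of $\theta$ that grows with the rank.

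Several ingredients below are due to others.
\begin{itemize}
\item The use of an auxiliary character to place $\Ind\psi$ in a tensor product of two odd representations is taken from \cite{DR17} and \cite{DR22}. The classes of \S\ref{s:rec} are a version of the diagonal classes in weights $(2,1,1)$ studied there and in \cite{BSV}. Proposition \ref{theta} is a variant of an identity in \cite{DHRV}.
\item Our proof of the reciprocity law is a computation near a cusp, in the manner of Kato \cite{Ka} and Fukaya \cite{Fu}. Burungale and Sangiovanni Vincentelli \cite{BS} prove a law of the same shape for the product of an Eisenstein class and a theta class of an imaginary quadratic field.
\item Skew-Hermitian presentations of Selmer modules go back to Mazur--Rubin \cite{MR} and Nekov\'a\v r \cite{Ne}, and the patching of Selmer groups along an ultrafilter to Sweeting \cite{Sw}. Tame deformations in which the lifting of Selmer classes is obstructed by a choice of Frobenius elements appear, for imaginary fields, in \cite{OA}; see the exposition \cite{BT}. Lemma \ref{massey} is a many-variable form of that argument, and is proved here in full.
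\end{itemize}

\section{Heegner cycles}\label{s:cycles}

Write $x\mapsto x'$ for the conjugation of $K\subset\R$, and embed $K$ in $\R^2$ by $x\mapsto(x,x')$. Fix an ideal $\fn$ with $\cO_K/\fn\simeq\Z/N$. Let $\fa\subset K$ be a lattice whose order has conductor prime to $N$. For $t>0$, the identification $(x,y)\mapsto x+ity$ of $\R^2$ with $\C$ turns $(\R^2/\fa,\ \fn^{-1}\fa/\fa)$ into a point $z_\fa(t)$ of $X_0(N)$.

If $\Nm\alpha>0$ then $z_{\alpha\fa}(t\alpha/\alpha')=z_\fa(t)$. Hence, if $u>1$ generates the totally positive units preserving $\fa$, the path $z_\fa([1,u^2])$ is closed. Its homology class is $\gamma_\fa$, and it depends only on the narrow class of $\fa$. If $\Nm\alpha<0$, then $\gamma_{\alpha\fa}$ is the complex conjugate of $\gamma_\fa$.

For a character $\Psi$ of $G_c$ put $\gamma_c(\Psi)=\sum_\fa\Psi(\fa)\gamma_\fa$ and $\theta_c(\Psi)=\pi_*\gamma_c(\Psi)$. The \emph{sign} of $\Psi$ is its value on $\alpha\cO_c$ for $\Nm\alpha<0$. If $\Psi$ has sign $\pm1$, then $\theta_c(\Psi)$ lies in the corresponding eigenspace of complex conjugation. We regard it as a scalar by fixing bases of $H_1(E(\C),\Z_p)^\pm$. If $\ell\nmid c$ is inert, the definition of $T_\ell$ gives
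\begin{equation}\label{norm}
\theta_{c\ell}(\Psi)=a_\ell\,\theta_c(\Psi)\qquad\text{for characters $\Psi$ of $G_c$.}
\end{equation}

We need a supply of non-zero periods. A statement like the next one is proved by Ash and Yasaki \cite{AY} under the generalised Riemann hypothesis. The last part of the proof is an averaging argument of the kind used by Rohrlich \cite{Ro}.

\begin{lemma}\label{span}
Let $\fn_1$ be an ideal with $\cO_K/\fn_1\simeq\Z/N_1$, where all primes dividing $N_1$ split. The cycles $\gamma_\fb$ of level $\fn_1$, for lattices $\fb$ of conductor prime to $N_1p$, span $H_1(X_0(N_1)(\C),\C)$.
\end{lemma}

\begin{proof}
Let $\omega$ be a harmonic differential whose periods along these cycles vanish. Let $g_0=\left(\begin{smallmatrix}a&b\\c_1&d\end{smallmatrix}\right)\in\Gamma_0(N_1)$ be the matrix of a totally positive unit $u\ne1$ in a basis of $\cO_K$ adapted to $\fn_1$. Replacing $u$ by a power, we may assume that $p\mid c_1$ and $|a|>1$. Note that $\Nm(a-u)=-bc_1$ is prime to $a$.

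For positive $r,j$ congruent to $1$ modulo a fixed, sufficiently divisible integer $J$, put
\[
c_j=-\frac{\Nm(a-u^j)}b,\qquad
g=\begin{pmatrix}a^r&-\Nm(a^r-u^{rj})/c_j\\ c_j&\Tr(u^{rj})-a^r\end{pmatrix}.
\]
Since $a-u^j$ divides $a^r-u^{rj}$, the matrix $g$ is integral. It has determinant $1$ and eigenvalue $u^{rj}$. At the primes dividing $bc_1$ the pair $(g,u^{rj})$ is close to $(g_0,u)$. So $\Z^2$, with $u^{rj}$ acting through $g$, is a lattice $\fb$ in $K$ whose order and level structure agree with those of $\cO_K$ at the primes dividing $N_1p$. The class of $g$ is a multiple of $\gamma_\fb$, and therefore $\int_\infty^{a^r/c_j}\omega=0$.

Let $w$ be the Fricke involution and let $Q=|a|^r$. We have shown that
\[
\lambda(x)=\int_\infty^{x/Q}w^*\omega
\]
takes the same value at all the integers $x=-\sgn(a^r)c_j/N_1$. For each prime $\ell\mid a$, the function $z\mapsto\Tr(u^{1+Jz})$ is analytic and non-constant on $\Z_\ell$, so its image contains an open set. Hence there is an integer $Q_0$, a power of $|a|$ independent of $r$, such that $\lambda$ is constant on an invertible residue class modulo $Q_0$.

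The primitive of $w^*\omega$ vanishing at $\infty$ has the form
\[
F(x+iy)=\sum_{n\ne0}A_ne^{2\pi inx}e^{-2\pi|n|y},\qquad A_n=O(|n|^{-1/2+\delta})\ \text{ for all }\delta>0 .
\]
Cutting the path of integration at height $Q^{-3/2}$ gives
\[
\lambda(x)=F\Big(\frac xQ+\frac i{Q^{3/2}}\Big)-\tilde F\Big(-\frac{\overline{N_1x}}Q+\frac i{N_1Q^{1/2}}\Big),
\]
where $\tilde F$ is a series of the same kind and the bar is inversion modulo $Q$. Fix $n\neq0$, multiply by $e^{-2\pi inx/Q}$, and average over the $x$ modulo $Q$ in our residue class.

For large $r$ the left side gives $0$. In the first term on the right only the indices congruent to $n$ modulo $Q/Q_0$ survive, and those other than $n$ contribute $O(Q^{-1/4+2\delta})$. In the second term each coefficient is multiplied by an average of Kloosterman sums, which is $O(Q^{-1/2+\delta})$. That term is therefore $O(Q^{-1/4+2\delta})$ as well. Letting $r\to\infty$ gives $A_n=0$. Thus $\omega=0$.
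\end{proof}

\begin{cor}\label{aux}
Let $\psi$ be a character of $G$. There are an integer $c'$ prime to $Np$ and a character $\xi$ of $G_{c'}$, of sign opposite to that of $\psi$, with $\theta_{c'}(\xi)\neq0$. If $p=\fp\fp'$ splits in $K$, one can arrange that $\xi(\fp)\ne\psi(\fp)^{\pm1}$.
\end{cor}

\begin{proof}
Let $\varphi$ be the composite of $\pi_*$ with the projection to the eigenspace of the required sign. If $p$ is inert, Lemma \ref{span} shows that $\fb\mapsto\varphi(\gamma_\fb)$ is non-zero on some $G_{c'}$, and we take a non-zero Fourier coefficient.

If $p$ splits, write $(X-\psi(\fp))(X-\psi(\fp)^{-1})=\sum b_iX^i$. Let $\pi_0,\pi_1,\pi_2$ be the degeneracy maps from $X_0(Np^2)$ to $X_0(N)$. The linear form $\sum b_i\,\varphi\circ\pi_{i*}$ is non-zero, because $f(z)$, $f(pz)$, $f(p^2z)$ are linearly independent. By Lemma \ref{span} with $\fn_1=\fn\fp^2$, the function $\fb\mapsto\sum b_i\varphi(\gamma_{\fp^{-i}\fb})$ is non-zero on some $G_{c'}$. Its Fourier coefficient at $\xi$ is $\varphi(\gamma_{c'}(\xi))\sum b_i\xi(\fp)^i$.
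\end{proof}

\section{Factorisation of intersection numbers}\label{s:theta}

From now on we fix a block $R$ satisfying Hypothesis H, with tautological character $\Psi\colon G\to R^\times$. For each character $\psi\colon R\to O$ we choose $(c',\xi)$ as in Corollary \ref{aux}. Let $S$ be a finite set of primes containing the divisors of $NDp$ and of all the $c'$, such that the primes above $S$ generate the narrow class group of $K$. Write $\cO_S$ for the ring of $S$-integers of $K$. Divisibility is insensitive to extension of scalars, so we enlarge $O$ whenever convenient.

A prime $\ell\notin S$ is \emph{admissible of level} $e\ge1$ if it is inert in $K$, if
\[
\ell\equiv-1\pmod{p^e},\qquad a_\ell\not\equiv0\pmod p,
\]
and if every element of $\cO_S^\times$ is a $p^e$-th power modulo $\ell$. Let $\Delta_\ell$ be the quotient of order $p^e$ of $(\cO_K/\ell)^\times$.

The letter $m$ will denote a product of distinct admissible primes, each with a chosen level. Put $\Delta_m=\prod_{\ell\mid m}\Delta_\ell$. Sending an ideal $\fa$ prime to $m$ to the class of a generator of $\fa\cO_S$ defines a ring class character
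\[
\eta=\eta_m\colon G_m\longrightarrow\Delta_m ,
\]
which is \emph{trivial on the decomposition groups at the primes above $S$}. Let $B=B_m$ be the quotient of $O[\Delta_m]$ by the norm elements of the groups $\Delta_\ell$. It is a reduced local ring, finite and free over $O$. Put $\nu=\eta^{-1/2}$, with values in $B^\times$, and extend it by zero to ideals not prime to $m$.

For a ray class character $\chi$ of mixed signature, unramified outside $S$, let $\vartheta_{\chi\nu}\in B[[q]]$ be Hecke's theta series of weight one attached to $\chi\nu$. Let $\langle\ ,\ \rangle$ be the intersection pairing on $X_0(N)$.

\begin{proposition}\label{theta}
There are positive integers $d,d_{1j},d_{2j}$ supported on $S\setminus\{p\}$, constants $c_j\in L$, and characters $\chi_{1j},\chi_{2j}$ of mixed signature unramified outside $S\setminus\{p\}$, with $j$ in a finite set, such that
\[
\chi_{1j}\chi_{2j}=\psi^{-1},\qquad\chi_{1j}\chi_{2j}'=\xi,
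\]
and such that for every $m$,
\[
\sum_{(n,N)=1}\big\langle\gamma_{cm}(\psi\eta),T_n\gamma_{c'}(\xi)\big\rangle q^{dn}
=U_m\Big(\sum_jc_j\,\vartheta_{\chi_{1j}\nu}(d_{1j}z)\,\vartheta_{\chi_{2j}\nu}(d_{2j}z)\Big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: intersection numbers.} Every $\Q$-linear endomorphism of $K$ has the form $\phi(x)=\alpha x+\beta x'$, with determinant $\Nm\alpha-\Nm\beta$. Suppose this is positive. The geodesic of complex structures $x+ity$ has endpoints $0$ and $\infty$, and its image under $\phi$ has endpoints $\beta/\alpha'$ and $\alpha/\beta'$. The two cross exactly when $\Nm\alpha>0>\Nm\beta$, and the direction of crossing is given by $\sgn(\alpha\beta)$. Put $s(\phi)=\sgn(\alpha\beta)$ in this case and $s(\phi)=0$ otherwise. For $n$ prime to $N$ we then have
\[
\langle\gamma_\fa,T_n\gamma_\fb\rangle=\pm\tfrac12\sum_\phi s(\phi).
\]
Here $\phi$ runs over the maps $\fb\to\fa$ of degree $n$ respecting the level structures, modulo the totally positive units of the two orders.

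Let $\fa$ be an invertible $\cO_c$-ideal prime to $m$. The classes of $G_{cm}$ above it are represented by the lattices $\fa_y=\{x\in\fa: x\bmod m\in\Z y\}$, where $y$ runs over $(\cO_K/m)^\times/(\Z/m)^\times$ modulo the totally positive units of $\cO_c$. One has $\eta(\fa_y)=\eta(\fa)\eta(y)^{-1}=\eta(\fa)\nu(y)^2$. A map $\fb\to\fa_y$ of degree $n$ is a map $\phi\colon\fb\to\fa$ of degree $mn$ whose image modulo $m$ lies on the line $y$. We claim that for any $\phi$ of degree divisible by $m$,
\begin{equation}\label{weight}
\sum_{y\,\supset\,\mathrm{im}\,\phi}\nu(y)^2=\nu(\alpha)\nu(\beta)\quad\text{in }B .
\end{equation}
It is enough to treat $m=\ell$. If $\phi\equiv0$ modulo $\ell$, both sides vanish in $B$. Otherwise $\alpha\alpha'\equiv\beta\beta'\not\equiv0$, and the image is a single line $y$, which satisfies $y/y'\equiv\alpha/\beta'$. Since $\nu(x')=\nu(x)^{-1}$, the claim follows.

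\emph{Step 2: summing over classes.} Let $K_S=\prod_{v\in S}K\otimes\Q_v$. For $s\in K_S^\times$ let $\|s\|$ be the norm of the ideal it defines. Let $\Phi$ be the characteristic function of the set of $(\alpha,\beta)\in K_S^2$ for which $\phi$ maps the completion of $\cO_{c'}$ into that of $\cO_c$, respects the level structures, and is invertible at the primes dividing $N$. This set is compact and open.

Choose a compact open subgroup $\cU\subset K_S^\times$, maximal at $p$ and stable under conjugation, which preserves both orders and is such that $\cU\times\cU$ fixes $\Phi$. Let $\cO_{S,+}^\times$ be the group of totally positive $S$-units and put $\mathcal E=\cO_{S,+}^\times\cap\cU$. Then $\mathrm{Cl}=K_S^\times/\cO_{S,+}^\times\cU$ is a narrow ray class group of $K$. Define a function on $\mathrm{Cl}^2$ by
\[
F(s,t)=\sum_{\substack{\alpha,\beta\in\cO_S/\mathcal E\\ \Nm\alpha>0>\Nm\beta}}
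\sgn(\alpha\beta)\,\nu(\alpha)\nu(\beta)\,\Phi(\alpha s,\beta t)\,q^{|\Nm\alpha|\|s\|+|\Nm\beta|\|t\|}.
\]
For $a,b\in K_S^\times$, the terms of $F(b/a,b'/a)$ correspond to the maps $\phi\colon b\cO_{c'}\to a\cO_c$ of degree prime to $N$ respecting the level structures. The exponent of $q$ is $(c/c')\deg\phi$. By Step 1, the coefficient of $q^{mnc/c'}$ in
\begin{equation}\label{total}
\sum_{a,b\in\mathrm{Cl}}\psi(a)\xi(b)F(b/a,b'/a)
\end{equation}
is $c_0\langle\gamma_{cm}(\psi\eta),T_n\gamma_{c'}(\xi)\rangle$ if $(n,N)=1$, and $0$ otherwise. The constant $c_0\in\Q^\times$ accounts for indices of unit groups and class groups, and does not depend on $m$.

\emph{Step 3: Fourier expansion.} By orthogonality, \eqref{total} is the sum of the series
\[
\sum_{s,t\in\mathrm{Cl}}\chi_1(s)\chi_2(t)F(s,t)
\]
over the pairs of characters with $\chi_1\chi_2=\psi^{-1}$ and $\chi_1\chi_2'=\xi$. Write $\Phi$ as a finite sum of $\cU\times\cU$-invariant products $\Phi_1\otimes\Phi_2$, each factor being the characteristic function of $\cO_K\otimes\Z_p$ at $p$. Each of the above series becomes a sum of products of two factors, and the first factor unfolds to
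\[
\sum_{\substack{\alpha\in\cO_S/\cO_{S,+}^\times\\ \Nm\alpha>0}}\sgn(\alpha)\chi_1(\alpha)^{-1}\nu(\alpha)
\sum_{s\in K_S^\times/\cU}\chi_1(s)\Phi_1(s)\,q^{\Nm(\alpha\cO_S)\|s\|}.
\]
Here $\chi_1(\alpha)$ is the value at the image of $\alpha$ in $K_S^\times$.

The terms $\pm\alpha$ cancel unless $\chi_1$ has mixed signature. In that case the outer sum is twice the sum of $\chi_1\nu$ over the integral ideals prime to $S$. The Dirichlet series $\sum\chi_1(s)\Phi_1(s)\|s\|^{-z}$ is a Tate integral. It equals the product of the Euler factors of $\chi_1$ at $S$ times a polynomial in the $v^{\pm z}$, for $v\in S\setminus\{p\}$. These are also the Euler factors of $\chi_1\nu$, because $\nu$ is trivial at $S$. Hence the factor is a combination of finitely many series $\vartheta_{\chi_1\nu}(d_1z)$, where the positive rational numbers $d_1$ and the coefficients do not depend on $m$.

The second factor is treated in the same way, after multiplying $\beta$ by an $S$-unit of negative norm. Rescaling $z$ to clear denominators completes the proof.
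\end{proof}

\section{A reciprocity law in weight one}\label{s:rec}

Let $M\ge5$ be prime to $p$. The modular curves of this section are taken over $\Z[1/Mp]$, and all the elliptic curves they classify carry an embedding of $\mu_M$. Let $Y_n$ be the curve classifying in addition a cyclic subgroup of order $p^n$, and let $\cC_n$ be the universal subgroup, viewed as an \'etale sheaf.

For a finite extension $F/\Q_p$, the Tate curve with its subgroup $\mu_{p^n}$ is a point of $Y_n$ over $\cO_F[[q]][1/pq]$. This ring is factorial. So a class $u\in H^1(Y_{n,F},\cC_n)$ pulls back to the Kummer class of an element $u(q)\in F^\times q^\Z\cO_F[[q]]^\times$. Put
\[
\mathrm Du=q\,u'(q)/u(q)\in(\cO_F/p^n)[[q]].
\]
This depends only on the image of $u$ over $\bar\Q_p$. Let $S_1^{\mathrm{ord}}\subset\Z_p[[q]]$ be Hida's module of ordinary $p$-adic cusp forms of weight one and level $M$, and let $\breve\Z_p=W(\bar{\mathbf F}_p)$.

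\begin{theorem}[Hida, Mazur--Wiles, Ohta]\label{ohta}
There is a finite free $\Z_p$-module $\cH$, with commuting actions of the Hecke operators and of $G_\Q$, unramified outside $Mp$, together with $G_\Q$-equivariant maps $r_n\colon\cH\to H^1(Y_{n,\bar\Q},\cC_n)$, such that:
\begin{enumerate}
\item[(a)] $\Fr_\ell^2-T_\ell\Fr_\ell+\langle\ell\rangle=0$ on $\cH$ for all $\ell\nmid Mp$.
\item[(b)] There is an exact sequence $0\to\cH^+\to\cH\to\cH^-\to0$ of free $\Z_p$-modules, respected by the Hecke operators and by $G_{\Q_p}$. Both $\cH^+$ and $\cH^-$ are unramified, with $\Fr_p$ acting as $\langle p\rangle U_p^{-1}$ and $U_p$ respectively.
\item[(c)] There is a Hecke and Galois equivariant isomorphism $\mathcal D\colon\cH^-\otimes\breve\Z_p\to S_1^{\mathrm{ord}}\otimes\breve\Z_p$ with $\mathrm Dr_n(x)\equiv\mathcal Dx\pmod{p^n}$ for all $x\in\cH$.
\end{enumerate}
\end{theorem}

This is the weight one specialisation of the $\Lambda$-adic Eichler--Shimura isomorphism of \cite{Oh95}, extended to all eigenspaces in \cite{Oh00}; see also \cite[\S1.7]{FK}. The translation is as follows. After an Atkin--Lehner involution, Ohta's module is the limit of the $U_p$-ordinary parts of the Tate modules of the Jacobians of the curves $X_1(Mp^n)$ classifying embeddings of $\mu_{Mp^n}$, along the maps $z\mapsto pz$. His isomorphism sends $(x_n)$ to the $\Lambda$-adic form whose image at level $n$ is
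\[
\sum_{a\in(\Z/p^n)^\times}[a^{-1}]\,\langle a\rangle U_p^n\,\mathrm{HT}(x_n),
\]
where $\mathrm{HT}$ is the Hodge--Tate map to differentials. That map is the limit of the logarithmic derivatives of Kummer functions \cite{Co}, so its $q$-expansion is computed by $\mathrm D$. Weight one is the specialisation $[a]\mapsto a^{-1}$. We let $\cH$ be the corresponding module of coinvariants and put $r_n(x)=\sum_a a\langle a\rangle U_p^nx_n\bmod p^n$. The operator $\langle a\rangle$ multiplies this class by $a^{-1}$. It therefore descends uniquely to a class with coefficients in $\cC_n$, because the cohomology of $(\Z/p^n)^\times$ acting on $\Z/p^n$ by multiplication vanishes.

\medskip
If $J$ is a Jacobian and $\kappa\in H^1(F,T_pJ)$, we write $\exp^*\kappa$ for the invariant differential $\omega$ such that the Tate pairing of $\kappa$ with $P\in J(F)$ is $\Tr_{F/\Q_p}\log_\omega P$. This commutes with restriction to larger fields, and so extends to twists of $T_pJ$ by Artin representations. Its kernel is $H^1_f$.

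Let $B$ be a reduced local $O$-algebra, finite and free over $O$. Let $g,h\in B[[q]]$ be classical cusp forms of weight one and level $M$, which are eigenforms for the $T_\ell$ with $\ell\nmid M$ and have mutually inverse characters. Assume that their Galois representations $\rho_g,\rho_h$ are realised on $B^2$ and are residually absolutely irreducible. Assume also that their Hecke polynomials at $p$ have roots $\alpha\ne\beta$ and $\alpha'\ne\beta'$ in $O$.

Choose linear forms $e\in\rho_g^\vee$ and $e'\in\rho_h^\vee$ with $e\circ\Fr_p=\alpha e$ and $e'\circ\Fr_p=\alpha'e'$. Let $F/\Q_p$ be a finite unramified extension over which both representations become trivial. Choose units $\Omega,\Omega'$ of $\cO_F\otimes O$ on which Frobenius acts by $\alpha$ and $\alpha'$. Put $W=\rho_g^\vee\otimes_B\rho_h^\vee$ and $w=\alpha\alpha'$.

\begin{theorem}\label{rec}
For every homomorphism $i\colon E\to J_1(M)$ there is a class $\kappa\in H^1(\Q,T_pE\otimes W)$, unramified outside $Mp$, with
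\[
\exp^*\res_p\kappa=\pm(\alpha-\beta)(\alpha'-\beta')\,\frac{pw-a_p+w^{-1}}p\cdot i^*\Big(gh\frac{dq}q\Big)\otimes\Omega\Omega'\,e\otimes e' .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: classes attached to $g$ and $h$.} Let $g_\alpha=g(q)-\beta g(q^p)$. By (b) and (c), $\mathcal D$ identifies $\cH^-$ with the forms on which the Frobenius of $\breve\Z_p$ acts as $U_p$. So $\Omega g_\alpha=\mathcal D\bar x$ for some $\bar x\in\cH^-\otimes B$. The operator $\Fr_p-\langle p\rangle U_p^{-1}$ kills $\cH^+$, and so defines a Hecke equivariant map $\cH^-\to\cH$. The image $x$ of $\bar x$ lies in the $g_\alpha$-eigenspace of $\cH\otimes B$, and $\mathcal Dx=(\alpha-\beta)\Omega g_\alpha$.

By (a) and \cite{BLR}, this torsion-free eigenspace is $\rho_g$-isotypic after inverting $p$. Hence $B[G_\Q]$ acts on it through its image in $\mathrm{End}_B(\rho_g)$, which is everything by residual irreducibility. The formula $j(v)=(v\otimes e)x$ then defines an equivariant map $j\colon\rho_g\to\cH\otimes B$. In $\mathrm{End}_B(\rho_g)$ one has $((\Fr_p-\beta)v)\otimes e=e(v)(\Fr_p-\beta)$. Applying both sides to $x$ and projecting to $\cH^-\otimes B$ gives $\mathcal Dj(v)=e(v)\mathcal Dx$.

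The sheaf $\cC_n$ has no geometric global sections. So the invariant class $\alpha^{1-n}r_n\circ j$ comes from a unique class $u_n\in H^1(Y_n,\cC_n\otimes\rho_g^\vee)$, and
\begin{equation}\label{Du}
U_p^{n-1}\mathrm Du_n\equiv\mathbf g:=(\alpha-\beta)\Omega\,g_\alpha\otimes e\pmod{p^n}.
\end{equation}
The class $u_n$ is unramified at the cusps. Indeed, $G_{\Q^{\mathrm{ab}}}$ acts trivially on the cohomology of $\cC_n$ over the geometric punctured neighbourhoods of the cusps, and has no invariants in the reduction of $\rho_g^\vee$. Thus $u_n$ extends to the complete curve, with coefficients in the direct image sheaf. Define $v_n$ and $\mathbf h$ in the same way from $h$.

\emph{Step 2: the global class.} Let $Z_n$ be the complete curve classifying elliptic curves $\mathcal E$ with a decomposition $\mathcal E[p^n]=C_1\oplus C_2$ into cyclic subgroups. Dividing by $C_1$ and by $C_2$ gives two maps to the compactification of $Y_n$, under which $\cC_n$ pulls back to $C_2$ and to $C_1$. Pull back $u_n$ by the first map and $v_n$ by the second. Take their cup product with respect to the Weil pairing, and then the trace to $Z_1$. This gives
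\[
b_n\in H^2(Z_1,\mu_{p^n}\otimes W).
\]
After subtracting a multiple of the class of a rational cusp, we may assume that $b_n$ is geometrically trivial. This does not change its values at other points.

The Leray spectral sequence then gives $\kappa_n\in H^1(\Z[1/Mp],J[p^n]\otimes W)$, where $J$ is the Jacobian of $Z_1$. By Lichtenbaum's description of the Tate pairing, the local pairing of $\kappa_n$ with a divisor $P_1-P_0$ is $\pm(\mathrm{inv}\,b_n(P_1)-\mathrm{inv}\,b_n(P_0))$. By compactness, a subsequence of the $\kappa_n$ converges to a class $\kappa_\infty$ with coefficients in $T_pJ\otimes W$.

\emph{Step 3: computation near a cusp.} Let $\zeta$ be a primitive $p^n$-th root of unity, $\zeta_p=\zeta^{p^{n-1}}$, $F_n=F(\zeta)$ and $F_1=F(\zeta_p)$. A non-zero $x\in p\cO_{F_1}$ defines a point of $Z_1(F_1)$, namely the Tate curve of parameter $q=x^p$ with $C_1=\langle x\rangle$ and $C_2=\langle\zeta_px\rangle$. We claim that
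\begin{equation}\label{claim}
\exp^*\res_p\kappa_\infty=\pm p^{-1}\,\mathbf g(x)\otimes\mathbf h(\zeta_px)\,\frac{dx}x .
\end{equation}

By bilinearity we may choose $\Z_p$-bases of $\rho_g^\vee$ and $\rho_h^\vee$ and work with one coordinate of each. Then $u_n$ and $v_n$ are represented on the Tate curve by series $u,v\in p^\Z\cO_F[[t]]^\times$. No power of $t$ is needed, since $\mathbf g$ and $\mathbf h$ have no constant term. Write $tu'/u=\sum g_it^i$ and $tv'/v=\sum h_jt^j$.

The fibre of $Z_n$ above $x$ is the spectrum of $F_n[t]/(t^{p^{n-1}}-x)$, with $C_1=\langle t\rangle$ and $C_2=\langle\zeta t\rangle$. The two quotients are the Tate curves of parameters $t$ and $\zeta t$. The Weil pairing becomes the map $\mu_{p^n}\otimes\mu_{p^n}\to\mu_{p^n}$ sending $\zeta\otimes\zeta$ to $\zeta^{\pm1}$. Hence
\[
\mathrm{inv}\,b_n(x)=\pm\big[\,\mathrm N\{u(t),v(\zeta t)\}\,\big].
\]
Here $\mathrm N$ is the norm to $K_2(F_n)$, and $[\ ]$ is the Hilbert symbol, written as an exponent of $\zeta$.

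This norm is the value at $T=\zeta-1$ of the norm $s$ of $\{u(t),v((1+T)t)\}$ along the finite free extension $\cO_F[[t,T]]$ of $\mathcal A=\cO_F[[x,T]]$, with $p$ inverted. The group $K_2$ of a local ring is generated by symbols. Together with the projection formula, this shows that $s$ is a finite sum of symbols $\{a,b\}$ with $a,b\in p^\Z\mathcal A^\times$. Since $\dlog$ takes norms to traces,
\[
\dlog s=\Xi\,dx\wedge\frac{dT}{1+T},\qquad
\Xi=\frac1x\sum_{p^{n-1}\mid i+j}g_ih_j(1+T)^jx^{(i+j)/p^{n-1}}\in\mathcal A .
\]

Let $\partial=(1+T)\partial/\partial T$. The formula of Iwasawa and Sen \cite{Se} states that for $a\in1+p\cO_{F_n}$ and $b\in T^\Z\cO_F[[T]]^\times$,
\[
[a,b(\zeta-1)]=\pm p^{-n}\Tr_{F_n/\Q_p}\Big(\log a\cdot\frac{\partial b}b(\zeta-1)\Big).
\]
Take two points $x_0,x_1$ with $x_1\equiv x_0\pmod{p^r}$, and let $n\ge2r+2$. For a symbol $\{a,b\}$ occurring in $s$, let $a_i,b_i$ be the values at $(x_i,\zeta-1)$. Then
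\[
[a_1,b_1]-[a_0,b_0]=[a_1/a_0,b_1]-[b_1/b_0,a_0].
\]
We evaluate the right side with the help of four remarks.
\begin{itemize}
\item One has $\log(a_1/a_0)\equiv(x_1-x_0)(\partial_xa/a)(x_0,\zeta-1)$ modulo $p^{2r}$.
\item Each $x_i$ is the value of a polynomial in $(1+T)^{p^{n-1}}$, whose derivative is divisible by $p^{n-1}$.
\item A series representing $p$ has derivative in the different at $\zeta-1$, and so has logarithmic derivative divisible by $p^{n-2}$ there.
\item The map $p^{-n}\Tr_{F_n/\Q_p}$ sends integers into $p^{-1}\Z_p$.
\end{itemize}
Summing over the symbols in $s$, we obtain
\[
\mathrm{inv}\,b_n(x_1)-\mathrm{inv}\,b_n(x_0)\equiv\pm p^{-n}\Tr_{F_n/\Q_p}\big(\Xi(x_0,\zeta-1)(x_1-x_0)\big)\pmod{p^{2r-1}}.
\]
The trace of $\zeta^j$ to $F_1$ is $p^{n-1}\zeta^j$ if $p^{n-1}\mid j$, and $0$ otherwise. By \eqref{Du}, the right side is therefore congruent to
\[
\pm p^{-1}\Tr_{F_1/\Q_p}\big(\mathbf g(x_0)\mathbf h(\zeta_px_0)(x_1-x_0)/x_0\big).
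\]
Let $n\to\infty$ and then $x_1\to x_0$. Since the trace form of $F_1$ is non-degenerate, this proves \eqref{claim}.

\emph{Step 4: descent to level $M$.} For a subgroup $C$ of order $p$, let $g_C$ be the pull-back to $\mathcal E$ of the value of $g$ at $\mathcal E/C$. The curve $Z_1$ is geometrically connected, so the weight two form with expansion $g_\alpha(x)h_{\alpha'}(\zeta_px)$ is $(g_{C_1}-\beta g)(h_{C_2}-\beta'h)$. We have
\[
\sum_Cg_C=p(\alpha+\beta)g,\qquad\sum_Ch_C=p(\alpha'+\beta')h,\qquad\sum_Cg_Ch_C=pT_p(gh).
\]
Since $\beta\beta'=w^{-1}$, these give
\[
\sum_{C_1\ne C_2}(g_{C_1}-\beta g)(h_{C_2}-\beta'h)=p\,(pw-T_p+w^{-1})(gh).
\]
Finally $dx/x=p^{-1}dq/q$. So we may take for $\kappa$ the image of $\kappa_\infty$ under the norm to $J_1(M)$ followed by the dual of $i$.
\end{proof}

For a ring class character $\Psi$ with values in a $\Z_p$-algebra, write $T(\Psi)=T_pE\otimes\Ind_K^\Q\Psi$.

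\begin{cor}\label{classes}
Let $\psi\colon R\to O$ be a character. There is a non-zero $C\in O$, independent of $m$, with the following property. For every $z\in H^1(\Q_p,T(\psi))$ there is a class $\kappa\in H^1(\Q,T(\psi\eta_m))$, with coefficients in $B_m$ and unramified outside $S$ and $m$, such that
\[
\res_p\kappa\equiv C\,\theta_{cm}(\psi\eta_m)\,z\pmod{H^1_f}.
\]
\end{cor}

The congruence makes sense because $T(\psi\eta_m)=T(\psi)\otimes_OB_m$ as a $G_{\Q_p}$-module.

\begin{proof}
Write Proposition \ref{theta} as $\Theta=U_m(\sum c_jg_jh_j)$. There is an integer $M_0$, supported on $S\setminus\{p\}$ and independent of $m$, such that $\Theta$ is a cusp form of weight two on $\Gamma_0(M_0)$, while $g_j$ and $h_j$ are forms on $\Gamma_1(M_0)\cap\Gamma_0(m^2)$. As $\psi$ and $\xi$ have opposite signs, the $f$-isotypic part of $\Theta$ is a fixed non-zero multiple of
\[
\theta_{cm}(\psi\eta)\,\theta_{c'}(\xi)\sum_{(n,N)=1}a_nq^{dn}.
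\]
Fix $i_0\colon E\to J_1(M_0)$ such that $i_0^*$ does not kill the last series. Let $i$ be its composite with pull-back along the map $z\mapsto m^2z$ from $X_1(M_0m^2)$ to $X_1(M_0)$. The trace of $\sum c_jg_jh_j$ along this map is $\varphi(m^2)T_m\Theta$, where $\varphi$ is Euler's function. Both $\varphi(m^2)$ and $a_m$ are prime to $p$. Hence $i^*(\sum c_jg_jh_j\,dq/q)$ equals $\theta_{cm}(\psi\eta)$ times a fixed non-zero differential on $E$, up to a unit.

Theorem \ref{rec} applies to each pair $(g_j,h_j)$. Indeed, $\chi_{1j}/\chi_{1j}'=\xi\psi^{-1}$ and $\chi_{2j}/\chi_{2j}'=(\xi\psi)^{-1}$ have sign $-1$, which gives residual irreducibility. The two Frobenius eigenvalues at $p$ are opposite if $p$ is inert, and distinct by Corollary \ref{aux} if $p$ splits. The factor $pw-a_p+w^{-1}$ is non-zero by the Hasse bound, because $w$ is a root of unity.

The module $W$ surjects onto $\Ind(\psi\eta)$, since $\chi_{1j}\chi_{2j}\nu^2=(\psi\eta)^{-1}$. On $G_{\Q_p}$ this surjection is the base change to $B_m$ of the one for $m=1$, so we may take $e,e',\Omega,\Omega'$ independent of $m$. The four choices of $(\alpha,\alpha')$ give vectors $\Omega\Omega'e\otimes e'$ which span $(F\otimes W)^{G_{\Q_p}}$. The required class is therefore a linear combination of the projections of the classes of Theorem \ref{rec}, with denominators independent of $m$.
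\end{proof}

\section{Selmer complexes and Pfaffians}\label{s:selmer}

The module $\Ind\Psi$ has a basis $e_1,e_2$ on which $G_K$ acts through $\Psi$ and $\Psi^{-1}$, and which is swapped by a fixed element outside $G_K$. The hyperbolic form $(e_1,e_2)=1$ and the Weil pairing give a perfect alternating pairing $\langle\ ,\ \rangle$ on $T(\Psi)$ with values in $R(1)$. The same applies to $\Psi\eta_m$ over $R[\Delta_m]$. Note that $T(\Psi)\simeq T(\Psi^{-1})$.

The fields $\Q(E[p^\infty])$ and $H_{cm}$ are ramified at disjoint sets of primes, so they are linearly disjoint. In particular the residual representation of $T(\Psi)$ has no $G_\Q$-invariants.

The module $T(\Psi)$ is a direct summand of the one induced from $T_pE\otimes O$ over $H$. For $v\in S$, let $\cK_v\subset H^1(\Q_v,T(\Psi))$ be the corresponding summand of the Kummer image of $E(H\otimes\Q_v)\hat\otimes O$. For an $R[\Delta_m]$-algebra $Q$ which is finite over $O$, let $\Sel_m(Q)$ be the group of classes in $H^1(\Q,T(\Psi\eta_m)\otimes Q)$ which are unramified outside $S$ and $m$ and lie in the image of $\cK_v\otimes_RQ$ at each $v\in S$.

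No condition is needed at $\ell\mid m$. There $\#E(\mathbf F_{\ell^2})=(\ell+1)^2-a_\ell^2$ is prime to $p$, so all the local cohomology vanishes, over $\Q_\ell$ and over $K_\ell$.

\begin{proposition}\label{matrix}
There is an integer $d\ge0$ and, for each $m$, an alternating $d\times d$ matrix $A_m$ with entries in the maximal ideal of $R[\Delta_m]$, such that:
\begin{enumerate}
\item[(a)] $\Sel_m(Q)=\ker(A_m\mid Q^d)$, functorially in $Q$.
\item[(b)] The cokernel of $A_m$ specialises to that of $A_{m'}$ for $m'\mid m$. Under $R[\Delta_m]\to R$ it specialises to $\mathcal X_R$.
\item[(c)] If $R$ is the principal block, the image of $\Pf(A_m)$ in $R$ lies in $I^{\max(r^+,r^-)}R$.
\end{enumerate}
\end{proposition}

By convention the Pfaffian is $0$ if $d$ is odd, and $1$ if $d=0$.

\begin{proof}
Each $\cK_v$ is cohomologically trivial. Indeed, suppose first that the inertia groups of $H/K$ at $v$ have order prime to $p$. The component groups of $E$ have order prime to $p$ by H(1) and H(3), so the claim follows from Lang's theorem; see \cite[\S4]{Ma}. Otherwise $v\mid c$ and $p\mid v-\chi_K(v)$, and all the local cohomology vanishes by H(4).

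So $\cK_v[-1]$ has a free resolution $P_v$ in degrees $0$ and $1$, which maps to the local cochain complex. Tate's local duality for $E$ says that
\begin{equation}\label{triangle}
P_v\longrightarrow R\Gamma(\Q_v,T(\Psi))\longrightarrow P_v^\vee[-2]
\end{equation}
is an exact triangle. Let $C^\bullet$ be the Selmer complex of $T(\Psi\eta_m)$ with local conditions $P_v\otimes R[\Delta_m]$. It is perfect and commutes with base change. The last term of \eqref{triangle} lives in degrees $1$ and $2$, so $H^1(C^\bullet\otimes Q)=\Sel_m(Q)$.

The complex $P_v\otimes P_v$ lives in degrees at most $2$. Its cup product into the truncation $\tau_{\ge2}$ of the local cochains therefore vanishes as a map of complexes, and there are no homotopies to choose. Global duality \cite[\S\S6.3--6.6]{Ne} now gives a functorial perfect pairing $C^\bullet\otimes C^\bullet\to R[\Delta_m][-3]$. It is skew-symmetric up to homotopy, because $\langle\ ,\ \rangle$ is alternating.

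We have $H^0(C^\bullet\otimes k)=0$. By duality, a minimal model of $C^\bullet$ has the form $[C^1\xrightarrow{\delta}C^2]$, with both terms free of rank $d=\dim_k\Sel_1(k)$. As $2$ is invertible, we can average to make the pairing strictly skew-symmetric. By minimality it identifies $C^2$ with the dual of $C^1$. The Leibniz rule gives $x\cup\delta y=\delta x\cup y=-y\cup\delta x$, so $\delta$ is given by an alternating matrix $A_m$. This proves (a). The cokernel is $H^2(C^\bullet)$, which commutes with base change and is dual to the Selmer group with divisible coefficients. This proves (b).

For (c), let $A$ be the image of $A_m$ over $R$, and write $I$ for $IR$. Let $Y\subset O^d$ be the kernel of $A$ modulo $I$; it is a direct summand. Local norms are surjective by cohomological triviality, so $Y$ contains $E(K)\otimes O$. The pairing
\[
\beta\colon Y\times Y\to I/I^2,\qquad\beta(y,z)=y^{t}Az,
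\]
is the Bockstein map followed by the duality pairing, and so is functorial.

Let $*$ be the involution of $R$ that inverts group elements. The $*$-semilinear involution of $T(\Psi)$ swapping $e_1$ and $e_2$ commutes with $G_\Q$, and is compatible with the pairing and the local conditions. It acts by $-1$ on $I/I^2$, and on $Y$ with eigenspaces $Y^\pm$ of rank at least $r^\pm$. Hence $\beta$ vanishes on $Y^+\times Y^+$ and on $Y^-\times Y^-$.

Extend a basis of $Y^+$ to a basis of $O^d$. An entry of $A$ with one index in $Y^+$ lies in $I$, and an entry with both indices in $Y^+$ lies in $I^2$. Every index occurs exactly once in each monomial of the Pfaffian, so $\Pf(A)\in I^{r^+}$. The same argument applies to $Y^-$.
\end{proof}

For a character $\psi\colon R\to O$, the triangle \eqref{triangle} shows that $\cK_v\otimes_\psi O$ is saturated in $H^1(\Q_v,T(\psi))$. It therefore equals $H^1_f$, which is the whole group for $v\neq p$.

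\begin{lemma}\label{kill}
For each $\psi$ there is a non-zero $C'\in O$, independent of $m$, such that $C'\theta_{cm}(\psi\eta_m)$ kills $\res_p\Sel_m(Q)$ for every Gorenstein $B_m$-algebra $Q$ of finite cardinality.
\end{lemma}

\begin{proof}
Pair $y\in\Sel_m(Q)$ with a class $\kappa$ of Corollary \ref{classes}. The local terms away from $p$ vanish. By global reciprocity, $C\theta_{cm}(\psi\eta_m)\res_py$ is orthogonal to $H^1(\Q_p,T(\psi))\otimes Q$. The cokernel of this group in $H^1(\Q_p,T(\psi)\otimes Q)$ is killed by the order of the finite group $H^2(\Q_p,T(\psi))$. Local duality gives the result.
\end{proof}

\section{Tame deformations}\label{s:tame}

Fix a non-principal ultrafilter on the positive integers. All limits in $n$ are taken along it, and statements about $n$ are required to hold only on a set belonging to it.

By H(2), the image of $G_\Q$ on $E[p]$ contains $-1$ and is absolutely irreducible. It also contains a semisimple element of determinant $-1$ and non-zero trace. We may therefore fix $\tau\in G_\Q$, of pro-order prime to $p$, which acts as such an element and is non-trivial on $K$. The cyclotomic character takes the value $-1$ on $\tau$. Its square acts trivially on
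\[
K_e=K\big(\mu_{p^e},(\cO_S^\times)^{1/p^e}\big),
\]
since $K_e/K(\mu_{p^e})$ is a $p$-extension. Hence a prime whose Frobenius agrees with $\tau$ on $K_e(E[p])$ is admissible of level $e$.

A \emph{family} is a sequence of integers $m_n=\ell_{1,n}\cdots\ell_{s,n}$, with $s$ fixed, such that the level of each $\ell_{i,n}$ tends to infinity. Choosing generators of the groups $\Delta_{\ell_{i,n}}$, and sending $1+X_i$ to them, presents $R[\Delta_{m_n}]$ as a quotient of
\[
\Lambda=R[[X_1,\dots,X_s]].
\]
The relations and the norm elements tend to $0$ in $\Lambda$. Lifting to the compact ring $\Lambda$, we define
\[
\bA=\lim A_{m_n},\qquad\bth=\lim a_{m_n}^{-1}\theta_{cm_n}(\Psi\eta_{m_n}).
\]
The matrix $\bA$ is alternating, and $\bth(0)=\theta_R$ by \eqref{norm}.

A family can be \emph{enlarged} by adding further sequences of primes, and hence further variables. Setting the new variables to $0$ recovers $\bth$, by \eqref{norm}. It also recovers the ideal generated by $\det\bA$, by Proposition \ref{matrix}(b).

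A \emph{point} is a local homomorphism $x\colon\Lambda\to O'$ with $x(X_i)\ne0$ for some $i$. Here $O'$ is the ring of integers of a local field $L'$ of either characteristic, with uniformiser $\varpi$. A \emph{cocycle at $x$} is a sequence of cocycles $y_n$ of $G_\Q$, unramified outside $S$ and $m_n$, with values in $T(\Psi\eta_{m_n})\otimes O'/\varpi^{e_n}$, where $e_n\to\infty$. We allow ourselves to lower the $e_n$. The same definition applies with $O'$ replaced by $O'[\eps]$, where $\eps^2=0$.

By Proposition \ref{matrix}(a), the kernel of $\bA(x)$ on $O'^d$ is identified with the module of classes of Selmer cocycles at $x$. In particular it does not change when the family is enlarged.

The group $\cG=\prod_nG_\Q$ acts, by passing to the limit, on a free $O'$-module $T_x=T_pE\otimes\Ind\Psi_x$ of rank $4$. Put $V=T_x\otimes L'$. A cocycle at $x$ has a limit, which is a cocycle of the abstract group $\cG$ with values in $T_x$. Let $\cG_0$ be the subgroup acting trivially on both $T_pE$ and $\Ind\Psi_x$.

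The character $\Psi_x$ takes the value $1+x(X_i)$ on a sequence of inertia elements, so $\Psi_x^2\ne1$. By linear disjointness, $V$ is absolutely irreducible, and a central element of $\cG/\cG_0$ acts on it by $-1$.

Let $\iota$ be the endomorphism acting by $1$ on $e_1$ and by $-1$ on $e_2$. It commutes with $G_K$ and anticommutes with $\tau$. Over the completions of $K$, the Kummer conditions are isotropic and stable under $\iota$. Cup products below are taken over $K$, with respect to $\langle\ ,\ \rangle$.

\begin{lemma}\label{massey}
Let $y_1,\dots,y_r$ be cocycles at $x$ whose limits are linearly independent in $H^1(\cG,V)$. Assume that for $a<b$ the class $\iota y_a\cup y_b$ is trivial at the primes above $S$. Then one can enlarge the family by variables $X_0',\dots,X_J'$, and find linearly independent linear forms $h_{ab}$ on $L'^{J+1}$, for $a<b$, with the following property.

For $t\in O'^{J+1}$, let $x_t$ be the extension of $x$, with values in $O'[\eps]$, sending $X_j'$ to $\eps t_j$. If $y_a$ lifts to a cocycle $y_a+\eps y'$ at $x_t$, and if $y'\cup y_b$ is trivial at the primes above $S$, then $h_{ab}(t)=0$.
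\end{lemma}

\begin{proof}
We omit the index $n$. The class $\iota y_a\cup y_b$ is locally trivial everywhere, and $\cO_S$ has class number one. So there is a $1$-cochain $z_{ab}$ of $G_K$, unramified outside $S$ and $m$ and with values in $O'/\varpi^e(1)$, such that $dz_{ab}=-\iota y_a\cup y_b$. In the limit, for $\sigma,\sigma'\in\cG_0$,
\begin{equation}\label{comm}
z_{ab}([\sigma,\sigma'])=\langle\iota y_a(\sigma),y_b(\sigma')\rangle-\langle\iota y_a(\sigma'),y_b(\sigma)\rangle .
\end{equation}

Because of the central element, $H^1(\cG/\cG_0,V)=0$, so the $y_a$ remain independent on $\cG_0$. Since $V$ is absolutely irreducible, the values of $(y_1,\dots,y_r)$ on $\cG_0$ span $V^r$. The right sides of \eqref{comm}, for $a<b$, are linearly independent bilinear forms on $V^r$. Hence there are commutators $c_1,\dots,c_J$ of elements of $\cG_0$ such that the vectors $(z_{ab}(c_j))_{a<b}$ span a space of dimension $\binom r2$. Put $c_0=1$.

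For each $j$ and each $n$, choose a new prime $\ell_j'$ with a Frobenius element that agrees with $c_j\tau$ on a large finite quotient of $G_\Q$. We take this quotient large enough for all the cochains above to factor through it, and to surject onto $\Gal(K_e(E[p])/\Q)$. For each fixed $e$ the commutator $c_j$ acts trivially on $K_e(E[p])$, because $K_e/K(\mu_{p^e})$ is abelian. So the $\ell_j'$ are admissible, of level tending to infinity. They define the enlarged family.

Let $\eta_j$ be the additive character of $G_K$ attached to $\ell_j'$ and to the chosen generator, and put $\eta_t=\sum t_j\eta_j$. At $x_t$ the action of $G_K$ is multiplied by $1+\eps\eta_t\iota$. Thus $dy'=-\eta_t\cup\iota y_a$, and
\[
\omega=y'\cup y_b+\eta_t\cup z_{ab}
\]
is a $2$-cocycle with values in $O'/\varpi^e(1)$. Its local invariants add up to zero.

At the primes above $S$ we have $\eta_t=0$, so the invariant vanishes by assumption. At the primes dividing $m$, which are inert, we again have $\eta_t=0$, and $y_b$ is locally a coboundary. At all other primes except the $\ell_j'$, the cocycle $\omega$ is unramified. So only the $\ell_j'$ contribute.

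The Frobenius of $K$ at $\ell_j'$ is $F_j=(c_j\tau)^2$, and $F_j-1$ acts invertibly. Locally $y_a=dv$, with $v=(F_j-1)^{-1}y_a(F_j)$, and
\[
\omega=(y'-\eta_t\cup\iota v)\cup y_b+\eta_t\cup(z_{ab}+\iota v\cup y_b).
\]
Both expressions in parentheses are cocycles. The first summand is trivial, since $y_b$ is locally a coboundary. The second is the cup product of $t_j\eta_j$ with an unramified cocycle, and $\eta_j$ is totally ramified. The invariant is therefore $u_jt_jH_{ab}(F_j)$, where $u_j$ is a unit independent of $a,b,t$, and
\[
H_{ab}(F)=z_{ab}(F)+\big\langle\iota(F-1)^{-1}y_a(F),\,y_b(F)\big\rangle .
\]
Passing to the limit, we find that $h_{ab}(t):=\sum_ju_jH_{ab}(F_j)t_j$ vanishes.

It remains to see that the $h_{ab}$ are independent. Write $F_j=c_j\cdot\tau c_j\tau^{-1}\cdot\tau^2$. The first two factors act trivially on $V$ and are killed by all the $y_a$. Moreover $\langle\iota\tau v,\tau w\rangle=\langle\iota v,w\rangle$, so $z_{ab}(\tau c_j\tau^{-1})=z_{ab}(c_j)$ by \eqref{comm}. Therefore
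\[
H_{ab}(F_j)-H_{ab}(F_0)=2z_{ab}(c_j),
\]
and the matrix $(H_{ab}(F_j))$ has rank $\binom r2$.
\end{proof}

Let $x$ be a point, and let $r$ be the rank of $\ker\bA(x)$; it has the same parity as $d$. In any enlarged family, extend $x$ by sending the new variables to $0$. Over the local ring at $\ker x$, the matrix $\bA$ is congruent to $\bA_0\oplus\bA_1$, where $\bA_1$ is invertible, $\bA_0$ has size $r$, and $\bA_0(x)=0$. Write $\bA_0(x_t)=\eps\,\partial_t\bA_0$. Then $t\mapsto\partial_t\bA_0$ is a linear map to the space of alternating $r\times r$ matrices over $L'$.

\begin{proposition}\label{generic}
Let $x$ be a point.
\begin{enumerate}
\item[(a)] The family can be enlarged so that $t\mapsto\partial_t\bA_0$ is surjective.
\item[(b)] If $L'$ has characteristic $0$ and $r>0$, then $\bth(x)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
A basis of $\ker\bA(x)$ gives Selmer cocycles $y_1,\dots,y_r$ at $x$. Their reductions modulo $\varpi$ are independent in the residual Selmer group, hence also on the diagonal subgroup $G_\Q\subset\cG$. The residual representation has no invariants, so $H^1(\cG,T_x)$ is torsion-free. Thus the limits are independent in $H^1(\cG,V)$.

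If $\partial_t\bA_0=0$, every vector of $\ker\bA(x)$ lifts to the kernel of $\bA(x_t)$ over $L'[\eps]$. After multiplying $t$ by a power of $\varpi$, the lifts can be taken integral. So each $y_a$ lifts to a Selmer cocycle $y_a+\eps y'$ at $x_t$. The new characters are trivial at $S$, so $y'$ satisfies the Kummer condition at the primes above $S$.

(a) Apply Lemma \ref{massey} to $y_1,\dots,y_r$. By the previous paragraph, the kernel of $t\mapsto\partial_t\bA_0$ is contained in the common kernel of $\binom r2$ independent linear forms. The map therefore has rank $\binom r2$.

(b) The restriction of $x$ to $R$ is given by a character $\psi$. Suppose that $\bth(x)\neq0$. By Lemma \ref{kill}, after multiplying the $y_a$ by $C'\bth(x)$ we may assume that they are trivial at $p$. Choose $z\in H^1(\Q_p,T(\psi))$ outside $H^1_f$. The classes of Corollary \ref{classes} form a cocycle $y_{r+1}$ at $x$, which satisfies the Kummer conditions away from $p$. Its limit is not torsion on $G_{\Q_p}$, so it is independent of the others.

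Apply Lemma \ref{massey} to $y_1,\dots,y_{r+1}$, and suppose that $\partial_t\bA_0=0$. After rescaling $t$, we have Selmer lifts $y_a+\eps y'$ for $a\le r$. By Lemma \ref{kill} they are killed at $p$ by $C'\bth(x_t)$, hence by its multiple $\lambda=C'\bth(x)^2$. Replacing $(t,y')$ by $(\lambda t,\lambda y')$, we may assume that $y'$ is trivial above $p$. The lemma now gives $h_{ab}(t)=0$ for all $a<b\le r+1$.

Thus a subspace of codimension at most $\binom r2$ lies in one of codimension $\binom{r+1}2$. This is impossible for $r>0$.
\end{proof}

\section{Proofs of the main results}\label{s:main}

\begin{theorem}\label{divide}
There is a family for which $\bth\in\Pf(\bA)\Lambda$.
\end{theorem}

\begin{proof}
If $d$ is odd, then $r>0$ at every point. In any family with $s\geq1$, Proposition \ref{generic}(b) gives $\bth=0$, and there is nothing more to prove. Assume that $d$ is even.

\emph{Step 1: the Pfaffian modulo $p$.} Start from a family with $s=2$, and take the point $x\colon\Lambda\to k[[Y]]$ sending both variables to $Y$. Enlarge the family as in Proposition \ref{generic}(a). The image of $\Pf(\bA)$ in $k((Y))[[X']]$ is a unit times $\Pf(\bA_0)$. The leading form of the latter is the Pfaffian of a matrix of independent linear forms, and is non-zero. We keep this enlarged family, and call its ring $\Lambda$ again. Then $\Pf(\bA)$ is non-zero in the domain $\Lambda\otimes_Rk$. By the local criterion for flatness,
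\begin{equation}\label{flat}
\Lambda/\Pf(\bA)\ \text{ is flat over $R$, and so has no $p$-torsion.}
\end{equation}

\emph{Step 2: divisibility after inverting $p$.} Fix a character $\psi\colon R\to O$. The ring $\Lambda_\psi=O[[X_1,\dots,X_s]][1/p]$ is regular, factorial and Jacobson, of dimension $s\ge2$. Its closed points other than the origin are points in the sense of \S\ref{s:tame}. Let $x$ be one of them. We claim that $\Pf(\bA)$ divides $\bth$ in the local ring at $x$.

This is clear if $r=0$. Otherwise enlarge the family as in Proposition \ref{generic}(a). In the new local ring, the entries of $\bA_0$ above the diagonal are part of a regular system of parameters. The generic Pfaffian is an irreducible polynomial, so $\Pf(\bA)$ is a prime element of this local ring. It defines an irreducible hypersurface through $x$. By Proposition \ref{generic}(b), $\bth$ vanishes at all closed points of this hypersurface other than the origin, and these are dense in it. So $\Pf(\bA)$ divides $\bth$ in the new local ring.

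Now set the new variables to $0$. This recovers the old $\bth$. It recovers the old Pfaffian up to a unit, since it recovers its square up to a unit and $\Lambda_\psi$ is factorial. The claim follows.

Thus $\bth/\Pf(\bA)$ has no pole away from the origin. The origin has codimension at least $2$, so $\bth/\Pf(\bA)\in\Lambda_\psi$.

\emph{Step 3: conclusion.} Since $\Lambda[1/p]=\prod_\psi\Lambda_\psi$, Step 2 shows that $p^a\bth\in\Pf(\bA)\Lambda$ for some $a$. By \eqref{flat} we may take $a=0$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Set all the variables to $0$ in Theorem \ref{divide}. This gives $\theta_R\in\Pf(\bA(0))R$. The matrix $\bA(0)$ is a limit of alternating $d\times d$ presentations of $\mathcal X_R$. These are all equivalent under the compact group $\mathrm{GL}_d(R)^2$, so $\bA(0)$ is also a presentation of $\mathcal X_R$. The Pfaffian of an alternating matrix annihilates its cokernel, and its square generates the Fitting ideal. This proves Theorem B.

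If $R$ is the principal block, then $\Pf(\bA(0))\in I^{\max(r^+,r^-)}R$ by Proposition \ref{matrix}(c), because ideals of $R$ are closed. In every other block $I$ generates the unit ideal. Since $O$ is faithfully flat over $\Z_p$, Theorem A follows.
\end{proof}

\begin{proof}[Proof of Theorem C]
The modules $\cK_v\otimes_\psi O$ are the Bloch--Kato conditions, so $\Sel(E,\psi)$ is dual to the cokernel of $\psi(\bA(0))$. Its length is therefore $2\ord\psi(\Pf\bA(0))$. Write $\theta_R=\lambda\Pf(\bA(0))$ with $\lambda\in R$. This gives \eqref{bound}. If both sides of \eqref{bound} are finite and equal for one $\psi$, then $\psi(\lambda)$ is a unit. As $R$ is local, $\lambda$ is a unit, and the second assertion follows.

Finally suppose that $L(E/K',1)\neq0$. Apply \eqref{bound} to each character $\psi$ of $\Gal(K'/K)$, with $c$ replaced by the conductor of $\psi$. By \eqref{popa}, $\theta(\psi)$ is a non-zero algebraic multiple of a fixed generator of $H_1(E(\C),\Z)^\pm$. For all but finitely many $p$, this multiple is a unit above $p$, Hypothesis H holds, and $p\nmid[K':K]$. For such $p$ the group $\Sel_{p^\infty}(E/K')\otimes O$ is the direct sum of the $\Sel(E,\psi)$, and these are all zero.
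\end{proof}

\end{document}
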